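\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Lip}{\operatorname{Lip}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\title{Hilbert transform along twisted Lipschitz vector fields in space: $L^2$ boundedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the $L^2$ bound in Stein's conjecture, locally in $\R^3$, for a class of vector fields that is open in the Lipschitz norm. The class consists of the small perturbations of the affine fields for which $v$, $(Dv)v$ and $(Dv)^2v$ are linearly independent. No second derivative is assumed.
\end{abstract}

\section{Introduction and statement of the main result}

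Let $v:\R^n\to\R^n$ be a Lipschitz vector field. For $0<\epsilon<h\le 1/(2\Lip v)$, the truncated Hilbert transform along $v$ is
\begin{equation}
H_v^{\epsilon,h}f(p):=\int_{\epsilon<|t|<h}f(p+tv(p))\,\frac{dt}{t}.
\end{equation}
The maps $p\mapsto p+tv(p)$ are bi-Lipschitz, so this operator has norm $O(\log(h/\epsilon))$ on $L^2$. Stein's conjecture asks for a bound independent of $\epsilon$. Zygmund's conjecture asks whether the averages
\begin{equation}
A_rf(p):=\frac1{2r}\int_{-r}^r f(p+tv(p))\,dt
\end{equation}
tend to $f(p)$ almost everywhere as $r\to0$. Both statements fail for H\"older fields of any exponent below one, see \cite{LL}.

Guo \cite{Guo} proved the $L^2$ bound for planar fields that are constant along a transversal family of Lipschitz curves, as a step towards Stein's conjecture. The planar problem has since been solved: the $L^2$ bound for the Hilbert transform is proved in \cite{OAI}, and the maximal inequality in \cite{Zyg}. For $n\ge3$, the uniform bounds known to us assume either much more smoothness or a special structure of the field.

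Our aim is to treat fields in $\R^3$ that have only the critical Lipschitz regularity. Where $v$ is differentiable, define its \emph{twist} by
\begin{equation}
\tau_v:=\det\big(v,\ (Dv)v,\ (Dv)^2v\big).
\end{equation}
This quantity involves first derivatives only. We state the main result in a normal form that makes sense in every dimension. Write points of $\R^{1+m}$ as $(x,y)$ with $x\in\R$ and $y\in\R^m$, let $\eta$ be the frequency dual to $y$, and let $v=(1,u)$.

\begin{thm}[Main Theorem]\label{main}
Let $\kappa\in\R^m\setminus\{0\}$, let $B$ be a real $m\times m$ matrix and let $\nu>0$. There are $c,C>0$, depending only on these data, with the following property. Let $\Omega$ be a measurable subset of the ball $\{|(x,y)|\le c\}$, and suppose that on $\Omega$
\begin{equation}\label{hyp}
u(x,y)=x\kappa+By+e(x,y),\qquad |e|\le c,\qquad \Lip e\le c .
\end{equation}
Then
\begin{equation}\label{mainest}
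\|H_{(1,u)}^{\epsilon,h}f\|_{L^2(\Omega)}\le C\|f\|_2\qquad(0<\epsilon<h\le c)
\end{equation}
for every $f\in L^2(\R^{1+m})$ whose Fourier transform is supported in
\begin{equation}
\Gamma:=\{\,|\eta\cdot\kappa|+|\eta\cdot B\kappa|\ge\nu|\eta|\,\}.
\end{equation}
In particular, if $m=2$ and $\det(\kappa,B\kappa)\ne0$, then we may choose $\nu$ so that \eqref{mainest} holds for every $f\in L^2(\R^3)$.
\end{thm}

For example, near the origin of $\R^3$ the theorem covers every field $u=(x,y_1)+e$ with $e$ small in the Lipschitz norm. Every Lipschitz map is nearly affine on each piece of a countable decomposition, so we also obtain a statement about arbitrary Lipschitz fields.

\begin{cor}\label{cor}
Let $v:\R^3\to\R^3$ be Lipschitz. The set $\{\tau_v\neq0\}$ is a countable union of measurable sets $\Omega$ for which
\begin{equation}\label{corest}
\sup_{0<\epsilon<h\le1/(2\Lip v)}\|H_v^{\epsilon,h}f\|_{L^2(\Omega)}\le C_\Omega\|f\|_2\qquad(f\in L^2(\R^3)).
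\end{equation}
If $v$ is also $C^1$, then \eqref{corest} holds for every compact $\Omega\subset\{\tau_v\ne0\}$.
\end{cor}

\begin{rem}
The twist has a meaning in line geometry. Infinitesimal incidence among the lines $p+\R v(p)$ is described by the quadratic form $q\mapsto\det(v,q,(Dv)q)$. At a point where $u=0$ and $Du=(\kappa,B)$, this form is $(\alpha,w)\mapsto\det(w,\alpha\kappa+Bw)$. It is nondegenerate exactly when $\det(\kappa,B\kappa)\neq0$. Thus $\tau_v\ne0$ says that the lines form a non-special complex.
\end{rem}

For the averages we obtain the following.

\begin{thm}\label{diff}
Let $v:\R^3\to\R^3$ be Lipschitz and $f\in L^2(\R^3)$. Put
\[
D_j(p):=\sup_{2^{-j-1}\le r\le2^{-j}}|A_rf(p)-f(p)|.
\]
The following statements hold for almost every $p$ with $\tau_v(p)\ne0$.
\begin{enumerate}
\item[(i)] For every $\delta>0$, the set of positive integers $j$ with $D_j(p)>\delta$ has density zero.
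\item[(ii)] If $\int|\hat f(\zeta)|^2(\log\log(10+|\zeta|))^2\,d\zeta<\infty$, then $A_rf(p)\to f(p)$ as $r\to0$.
\end{enumerate}
\end{thm}

These results fall short of the two conjectures in $\R^3$. We do not prove \eqref{corest} on the set where the twist vanishes. Theorem \ref{diff} either omits a set of scales of density zero or asks for a double logarithm of smoothness of $f$.

The proof of the Main Theorem combines two estimates that meet at the same threshold. Consider a function of frequency $|\eta|\sim\lambda$. At lengths below $\lambda^{-1/3}$, the field can be replaced in each of a family of thin tubes by a field depending on $x$ alone. For such fields the $L^2$ bound follows from Carleson's theorem, as Coifman and El Kohen observed (see \cite{BT}). At lengths above $\lambda^{-1/3}$, the twist makes the contributions of the individual scales summable.

The second estimate is the main new ingredient. Integration by parts is not available, since the relevant Jacobians are only bounded and measurable. We use instead that the lines issuing from a fixed plane $\{x=a\}$ foliate a slab. The commutator of the flows along two such foliations can be computed, up to a small relative error, from first derivatives of $u$. This gives a fixed gain for averages along the two flows, and we repeat the gain over many ratios of the two flow times.

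We close with the related work. Christ, Nagel, Stein and Wainger \cite{CNSW} treat smooth fields under a curvature condition, and Stein and Street \cite{SS} treat real analytic fields, in all dimensions. Katz \cite{Katz} used curvature for Lipschitz fields in the plane. The higher dimensional results of \cite{Zyg,Disk} concern fields of hyperplanes and fields of planes that meet transversally, whereas two lines in $\R^3$ generally miss each other. The idea of perturbing the one-variable case and estimating a commutator with Littlewood--Paley projections is that of \cite{Guo}. The reduction to one frequency band for general Lipschitz fields is due to Di Plinio, Guo, Thiele and Zorin-Kranich \cite{DGTZ}, and we follow the proof of it in \cite{OAI}. Commutators of Lipschitz flows were studied by Rampazzo and Sussmann \cite{RS}. For a survey of the area, see \cite{DP}.

\medskip
\noindent{\bf Outline of paper.} Section 2 derives Corollary \ref{cor}. Section 3 reduces the Main Theorem to two propositions, on short and on long scales, which are proved in Sections 4 and 5. Section 6 proves Theorem \ref{diff}.

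\medskip
\noindent{\bf Notations.} A norm without subscript is an $L^2$ norm or an operator norm. We call the $y$ variable vertical. From Section 3 on, the constants in $\lesssim$ and $O(\cdot)$, and the small constant $\gamma>0$, may change from line to line and depend only on $m,\kappa,B,\nu$. They do not depend on $c$, which is chosen small in terms of them.

\section{Proof of Corollary \ref{cor}}

\begin{lem}\label{pieces}
Let $v:\R^3\to\R^3$ be Lipschitz. The set $\{\tau_v\ne0\}$ is a countable union of measurable sets $\Omega$, each of which has the following form after a rigid motion. On $\Omega$ we have $v=v_1\cdot(1,u)$ with $\rho/2\le v_1\le2\rho$ for a constant $\rho>0$, and $(\Omega,u)$ satisfies the hypothesis of the Main Theorem with $m=2$ and $\Gamma=\R^3$. If $v$ is $C^1$, the sets $\Omega$ can be taken open.
\end{lem}

\begin{proof}
Fix a triple $(p_0,v_0,A)$ of a point, a vector and a matrix with $\det(v_0,Av_0,A^2v_0)\ne0$. Choose coordinates in which $p_0=0$ and $v_0=(\rho,0,0)$ with $\rho>0$. Write the last two rows of $A$ as $\rho(\kappa,B)$. Then
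\[
\det(v_0,Av_0,A^2v_0)=\rho^6\det(\kappa,B\kappa),
\]
so $\Gamma=\R^3$ for small $\nu$. The map $G(w)=(w_2,w_3)/w_1$ is smooth near $v_0$, with $G(v_0)=0$ and $DG(v_0)A=(\kappa,B)$. Hence there is $\delta>0$ such that $u=G\circ v$ has the required form on any set $\Omega$ satisfying
\begin{equation}\label{near}
|p-p_0|\le\delta,\quad|v(p)-v_0|\le\delta,\quad|v(p)-v(q)-A(p-q)|\le\delta|p-q|\qquad(p,q\in\Omega).
\end{equation}

Countably many of the open sets
\[
\{(p,w,A'):\ |p-p_0|<\delta,\ |w-v_0|<\delta,\ \|A'-A\|<\delta\}
\]
cover all triples with nonzero determinant. If $(p,v(p),Dv(p))$ lies in one of them, then for some integer $l$ the last inequality in \eqref{near} holds for all $q$ with $|q-p|<1/l$. Sort the points $p$ by the open set and by $l$, and cut each class into pieces of diameter less than $1/l$. If $v$ is $C^1$, then \eqref{near} holds on a small ball around each point of $\{\tau_v\neq0\}$.
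\end{proof}

Fix one of these sets $\Omega$, and put $h_0=\min(c/\rho,1/(4\Lip v))$. The part of the integral with $|t|\ge h_0$ is bounded on $L^2$ by Minkowski's inequality, so we may assume $h\le h_0$. Substituting $s=tv_1(p)$, we see that on $\Omega$
\[
\big|H_v^{\epsilon,h}f-H_{(1,u)}^{\rho\epsilon,\rho h}f\big|(p)\le\int_{|t|\in[\epsilon/2,2\epsilon]\cup[h/2,2h]}|f(p+tv(p))|\,\frac{dt}{|t|}.
\]
The right side is again bounded on $L^2$. So the Main Theorem gives \eqref{corest}. The assertion for $C^1$ fields follows by taking a finite subcover. \qed

\section{Strategy of the proof of the Main Theorem}

We first replace $u$ by a smooth field on a whole slab.

\begin{lem}\label{extend}
Under the hypothesis \eqref{hyp}, the field $u$ is a uniform limit on $\Omega$ of smooth fields on $[-c,c]\times\R^m$ that satisfy
\begin{equation}\label{H}
D_yu=B+O(c),\qquad \partial_xu+(D_yu)u=\kappa+O(c).
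\end{equation}
\end{lem}

\begin{proof}
Use coordinates $(x,w)$ on the slab, given by $y=w+xBw+x^2\kappa/2$, and put $u_0=Bw+x\kappa$. Differentiation in $x$ at fixed $w$ is the operator $\partial_x+u_0\cdot\nabla_y$. Thus
\[
(\partial_x+u_0\cdot\nabla_y)u_0=\kappa,\qquad D_yu_0=B(I+xB)^{-1}=B+O(c).
\]
In particular $u_0-x\kappa-By$ vanishes to second order at the origin. So on $\Omega$ the difference $\tilde e=u-u_0$, regarded as a function of $(x,w)$, has size and Lipschitz constant $O(c)$. Extend each component of $\tilde e$ to $\R^{1+m}$ with the same bounds, and mollify. For $u=u_0+\tilde e$ the first relation in \eqref{H} is clear, and
\[
\partial_xu+(D_yu)u=\kappa+(\partial_x+u_0\cdot\nabla_y)\tilde e+(D_yu)\tilde e=\kappa+O(c).\qedhere
\]
\end{proof}

For $|t|\le c$ define
\[
T_tf(x,y):=\mathbf 1_{|x|\le c}\,f(x+t,y+tu(x,y)).
\]
These operators are uniformly bounded on $L^2$. If the fields converge uniformly on $\Omega$, then $T_tf$ converges in $L^2(\Omega)$, first for continuous compactly supported $f$ and then by density. So all the operator estimates below pass to the limit on $\Omega$. Until the end of Section 5 we assume that $u$ is smooth and satisfies \eqref{H}. No estimate will depend on higher derivatives of $u$.

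A \emph{profile} is a real function $\psi$ on $\R$, supported in $[-1,1]$, with $\Lip\psi\le1$. For $h\le c$ put
\[
S_{\psi,h}:=\int h^{-1}\psi(t/h)\,T_t\,dt .
\]

\begin{thm}\label{kernels}
Let $S=\sum_jS_{\psi_j,2^{-j}}$ be a finite sum over distinct integers $j$ with $2^{-j}\le c$, where the $\psi_j$ are profiles of integral zero. If $\hat f$ is supported in $\Gamma$, then $\|Sf\|\lesssim\|f\|$.
\end{thm}

This implies the Main Theorem. Indeed, write $1/t=\sum_j2^j\psi(2^jt)$ with $\psi$ smooth, odd and supported in $1/4\le|t|\le1$. The sum over $\epsilon\le2^{-j}\le h$ differs from $t^{-1}\mathbf 1_{\epsilon<|t|<h}$ by a function of $L^1$ norm $O(1)$.

We need two facts about changes of the vertical variable.

\begin{lem}\label{compare}
Let $\Phi_i(x,y)=(x+t,\phi_i(x,y))$ for $i=0,1$, where $\phi_i(x,\cdot)-\mathrm{id}$ has Lipschitz constant at most $1/2$. Let $E'$ contain the segment from $\Phi_0(p)$ to $\Phi_1(p)$ for every $p\in E$. Then
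\[
\|G\circ\Phi_1-G\circ\Phi_0\|_{L^2(E)}\lesssim\sup_E|\Phi_1-\Phi_0|\ \|\nabla_yG\|_{L^2(E')}.
\]
\end{lem}

\begin{proof}
Apply the fundamental theorem of calculus along the segment. For each $s\in[0,1]$, the map $(1-s)\Phi_0+s\Phi_1$ is injective and has Jacobian at least $2^{-m}$.
\end{proof}

\begin{lem}\label{comm}
Let $g:\R^m\to\R^m$ be smooth with $\|Dg\|_\infty\le L$, and let $C_tF=F\circ(\mathrm{id}+tg)$ with $|t|L\le1/2$. Let $P$ be a Fourier multiplier on $\R^m$ whose symbol satisfies $|\partial^\alpha p(\eta)|\le C_\alpha(1+|\eta|)^{-|\alpha|}$ for all $\alpha$. Then $\|[P,C_t]\|\lesssim|t|L$, with a constant depending on the $C_\alpha$.
\end{lem}

\begin{proof}
We use Calder\'on's commutator theorem in the form given by Coifman and Meyer \cite{CM}: if $Q$ has symbol in $S^1_{1,0}$ and $b$ is Lipschitz, then $\|[b,Q]\|\lesssim\|\nabla b\|_\infty$. Since $[b\partial_i,P]=[b,P\partial_i]+P(\partial_ib)$, the operator $[b\cdot\nabla,P]$ has norm $\lesssim\Lip b$ for every vector field $b$.

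Let $b_t=g\circ(\mathrm{id}+tg)^{-1}$, so that $\Lip b_t\le2L$. Tested on smooth compactly supported functions,
\[
\frac{d}{dt}\,C_tPC_t^{-1}=C_t\,[b_t\cdot\nabla,P]\,C_t^{-1}.
\]
Integrate from $0$ to $t$ and multiply by $C_t$ on the right.
\end{proof}

Let $P_k$, $k\ge0$, be smooth vertical Littlewood--Paley operators with real symbols and $\sum_kP_k^2=I$. The symbol of $P_0$ is supported in $|\eta|\le2$, and for $k\geq1$ the symbol of $P_k$ is supported in $2^{k-1}\le|\eta|\le2^{k+1}$.

Let $S$ be a sum as in Theorem \ref{kernels} with largest scale $h$. For the moment no cancellation of the profiles is needed. Put $P=\sum_k\pm P_k$ with independent random signs. Lemma \ref{comm}, applied for each $x$, gives $\|[P,T_t]\|\lesssim|t|$, and hence $\|[P,S]\|\lesssim h$. The expectation of $P[P,S]$ is $S-\sum_kP_kSP_k$. Therefore
\begin{equation}\label{band}
\|Sf\|\lesssim\Big(\sum_k\|SP_kf\|^2\Big)^{1/2}+h\|f\|.
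\end{equation}
It remains to bound $S$ on one band, for which we use the next two propositions.

\begin{prop}\label{short}
Let $S$ be as in Theorem \ref{kernels}, with all scales $2^{-j}\le h\le c$. Then
\[
\|SF\|\lesssim\|F\|+h^3\|\nabla_yF\|.
\]
\end{prop}

\begin{prop}\label{long}
Let $\psi$ be any profile, $h\le c$ and $\lambda\ge h^{-3}$. If $\hat F$ is supported in $\Gamma\cap\{\lambda/2\le|\eta|\le2\lambda\}$, then
\[
\|S_{\psi,h}F\|\lesssim\Big(e^{-\gamma\sqrt{\log(\lambda h^3)}}+h^{1/8}\Big)\|F\|.
\]
\end{prop}

Take $F=P_kf$ and $\lambda=2^k$. Proposition \ref{short} handles all the scales $2^{-j}<\lambda^{-1/3}$ together. For the other scales, the bounds of Proposition \ref{long} have sum $O(1)$. Thus $\|SP_kf\|\lesssim\|P_kf\|$, and \eqref{band} proves Theorem \ref{kernels}.

\section{Carleson's theorem and proof of Proposition \ref{short}}

We use Carleson's theorem \cite{Ca} for Calder\'on--Zygmund kernels, which is a special case of the main theorem of \cite{ZK}. If $K\in L^1(\R)$ satisfies $|K(t)|\lesssim|t|^{-1}$, $|K'(t)|\lesssim t^{-2}$ and $|\hat K|\lesssim1$, then
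\begin{equation}\label{carleson}
\Big\|\sup_{N\in\R}\Big|\int K(t)e^{iNt}g(\cdot+t)\,dt\Big|\Big\|_{L^2(\R)}\lesssim\|g\|_{L^2(\R)}.
\end{equation}
We have $S=\int K(t)T_t\,dt$ with $K(t)=\sum_j2^j\psi_j(2^jt)$. This kernel satisfies the three conditions because the $\psi_j$ are profiles of integral zero. Also $\int|tK(t)|\,dt\lesssim h$.

Partition $[-c,c]$ into intervals of length between $h$ and $2h$. Fix one interval $I$ and a point $a\in I$. For $w\in h^2\Z^m$ define a line and the tubes around it by
\[
\ell_w(x)=w+(x-a)u(a,w),\qquad \mathcal T_w(R)=\{(x,y):|x-a|\le3h,\ |y-\ell_w(x)|\le Rh^2\}.
\]
For $|x-a|\le 3h$, the map $w\mapsto w+(x-a)u(a,w)$ is a bijection of $\R^m$ that changes distances by a factor between $1/2$ and $3/2$. Hence the sets $E_w=\mathcal T_w(\sqrt m)\cap(I\times\R^m)$ cover $I\times\R^m$, and for fixed $R$ the tubes $\mathcal T_w(R)$ have bounded overlap.

On $E_w$ we compare $u$ with the one-variable field $u_w(x):=u(x,\ell_w(x))$. Clearly
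\begin{equation}\label{freeze}
|u(x,y)-u_w(x)|\lesssim h^2\qquad\text{on }E_w.
\end{equation}
By \eqref{H},
\[
u_w'(x)=\kappa+O(c)+(D_yu)\,(u_w(a)-u_w(x)),
\]
so Gronwall's inequality gives $|u_w(x)-u(a,w)|\lesssim h$ on $I$. Consequently there is $R\lesssim1$ such that, for $(x,y)\in E_w$ and $|t|\le h$, the segment from $(x+t,y+tu(x,y))$ to $(x+t,y+tu_w(x))$ lies in $\mathcal T_w(R)$.

For $x\in I$ put
\[
S_wG(x,y)=\int K(t)\,G(x+t,y+tu_w(x))\,dt.
\]
If $\tilde G$ is the Fourier transform of $G$ in $y$, then that of $S_wG$ is
\[
\int K(t)e^{it\eta\cdot u_w(x)}\tilde G(x+t,\eta)\,dt.
\]
By \eqref{carleson} for each $\eta$ and Plancherel's theorem, $\|S_wG\|\lesssim\|G\|$. Taking $G=F\mathbf 1_{\mathcal T_w(R)}$ gives
\[
\|S_wF\|_{L^2(E_w)}\lesssim\|F\|_{L^2(\mathcal T_w(R))}.
\]
By \eqref{freeze} and Lemma \ref{compare},
\[
\|SF-S_wF\|_{L^2(E_w)}\lesssim h^2\int|tK(t)|\,dt\ \|\nabla_yF\|_{L^2(\mathcal T_w(R))}\lesssim h^3\|\nabla_yF\|_{L^2(\mathcal T_w(R))}.
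\]
Square these two estimates and sum over $w$ and $I$. \qed

\section{Proof of Proposition \ref{long}}

The first subsection describes the geometry of two foliations by lines. The second shows that a function of high frequency cannot be nearly invariant along both. The third iterates this fact, and the last returns to $S_{\psi,h}$.

Partition $[-c,c]$ again into intervals $I$ of length between $h$ and $2h$. A cutoff in $x$ does not change the vertical frequency support. So it suffices to estimate $S_{\psi,h}F$ on one slab $I\times\R^m$, assuming that $F$ is supported within distance $h$ of this slab and that $\|F\|=1$. All points and supports below lie within distance $10h$ of the slab.

\subsection{Two foliations by lines}

For $a\in I$, the lines issuing from the plane $\{x=a\}$ foliate this region. Let $V_a$ be their slope, defined by
\[
V_a\big(x,\ w+(x-a)u(a,w)\big)=u(a,w).
\]
The flow along these lines, and the corresponding operators, are
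\[
X^a_t(x,y):=(x+t,\ y+tV_a(x,y)),\qquad U^a_tG:=G\circ X^a_t .
\]
The slope $V_a$ is constant along the flow, so $U^a_tU^a_{t'}=U^a_{t+t'}$. By \eqref{H},
\begin{equation}\label{DV}
D_yV_a=B+O(c),\qquad\text{and hence}\qquad\|U^a_tG\|=(1+O(|t|))\,\|G\|.
\end{equation}

\begin{lem}\label{holonomy}
Let $a,b\in I$, $\theta=a-b$ and $|s|,|r|\le h$. Then
\begin{align}
X^a_sp-X^b_sp&=\big(0,\ s\theta(\kappa+O(c))\big),\label{first}\\
X^b_rX^a_sp-X^a_sX^b_rp&=\big(0,\ 2sr\theta(B\kappa+O(c))\big).\label{second}
\end{align}
\end{lem}

\begin{proof}
Differentiating the identity $V_a=u(a,y-(x-a)V_a)$ in $a$ gives
\[
(I+(x-a)D_yu)\,\partial_aV_a=\partial_xu+(D_yu)u,
\]
where $I$ is the identity matrix. By \eqref{H} we get $\partial_aV_a=\kappa+O(c)$. Integrating in $a$ proves \eqref{first}.

Since $V_b$ is constant along its own flow, \eqref{DV} and \eqref{first} give
\[
V_b(X^a_sp)-V_b(p)=V_b(X^a_sp)-V_b(X^b_sp)=s\theta(B\kappa+O(c)).
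\]
In the same way $V_a(X^b_rp)-V_a(p)=-r\theta(B\kappa+O(c))$. The vertical component of the left side of \eqref{second} equals
\[
r\big(V_b(X^a_sp)-V_b(p)\big)-s\big(V_a(X^b_rp)-V_a(p)\big),
\]
and \eqref{second} follows.
\end{proof}

\subsection{A fixed gain}

Let $Q$ be a vertical multiplier with symbol $q(\eta/\lambda)$, where $q$ is a fixed smooth function. We choose the symbol equal to $1$ on $\Gamma\cap\{\lambda/2\le|\eta|\le2\lambda\}$ and supported in
\begin{equation}\label{suppQ}
\lambda/4\le|\eta|\le4\lambda,\qquad|\eta\cdot\kappa|+|\eta\cdot B\kappa|\ge\nu|\eta|/2 .
\end{equation}
Thus $QF=F$. Lemma \ref{comm} and \eqref{DV} give
\begin{equation}\label{QU}
\|[Q,U^a_t]G\|\lesssim|t|\,\|G\|.
\end{equation}
Applying Lemma \ref{compare} and \eqref{second} to $QG$, we also get
\begin{equation}\label{UU}
\|[U^a_s,U^b_r]G\|\lesssim\lambda|sr\theta|\,\|G\|+\|G-QG\|.
\end{equation}
So the two flows nearly commute when $\lambda|sr\theta|$ is small. The next lemma shows that their failure to commute is detected once $\lambda|sr\theta|$ is of order one. Put
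\[
\omega_a(G,s):=\sup_{0\le t\le s}\|U^a_tG-G\|,\qquad\alpha:=\frac1{8(1+|\kappa|+|B\kappa|)} .
\]

\begin{lem}\label{gap}
If $0<s,r\le h$ and $\lambda sr|\theta|=\alpha$, then
\[
\|G\|\lesssim\omega_a(G,s)+\omega_b(G,r)+\|G-QG\|.
\]
\end{lem}

\begin{proof}
Replacing $G$ by $QG$, it suffices to prove $\|G\|\lesssim\omega:=\omega_a(G,s)+\omega_b(G,r)$ when $\hat G$ is supported in \eqref{suppQ}. Put
\[
z_1=sr\theta\kappa,\qquad z_2=2sr\theta B\kappa,\qquad G_i(x,y)=G(x,y+z_i).
\]
On \eqref{suppQ} we have $|\eta\cdot z_i|\le1$ and $|\eta\cdot z_1|+|\eta\cdot z_2|\gtrsim1$. By Plancherel's theorem,
\begin{equation}\label{planch}
\|G\|\lesssim\|G_1-G\|+\|G_2-G\|.
\end{equation}

Let $t=sr$, which is at most $\min(s,r)$. By Lemma \ref{holonomy},
\[
X^a_t=X^b_t+(0,z_1)+O(c/\lambda),\qquad X^b_rX^a_s=X^a_sX^b_r+(0,z_2)+O(c/\lambda),
\]
with vertical errors. Since $\|\nabla_yG\|\lesssim\lambda\|G\|$, Lemma \ref{compare} yields
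\[
\|U^a_tG-U^b_tG_1\|+\|U^a_sU^b_rG-U^b_rU^a_sG_2\|\lesssim c\|G\|.
\]
Together with \eqref{DV}, this gives
\begin{align*}
\|G_1-G\|&\lesssim\|U^b_t(G_1-G)\|\lesssim\|U^a_tG-U^b_tG\|+c\|G\|\lesssim\omega+c\|G\|,\\
\|G_2-G\|&\lesssim\|U^b_rU^a_s(G_2-G)\|\lesssim\|[U^a_s,U^b_r]G\|+c\|G\|\lesssim\omega+c\|G\|.
\end{align*}
Insert these bounds in \eqref{planch}. For $c$ small, the term $c\|G\|$ is absorbed by the left side.
\end{proof}

\subsection{Iteration}

Write $E_s:=s^{-1}\int_0^sU^a_t\,dt$ for the average along the first flow. We show that a function nearly invariant along the second flow has small long averages along the first.

\begin{lem}\label{iterate}
Suppose that $G$ is supported within distance $h$ of $I\times\R^m$, and that
\begin{equation}\label{Ghyp}
\|G\|\lesssim1,\qquad\|G-QG\|\lesssim h,\qquad\omega_b(G,r)\lesssim r/h\quad(0<r\le h).
\end{equation}
Let $n\ge1$ be an integer with $2^{n(n+1)}\le\lambda h^2|\theta|$, and put $\delta=2^{-n}$. Then
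\[
\|E_{\delta h}G\|^2\lesssim e^{-\gamma n}+h .
\]
\end{lem}

\begin{proof}
For $0\le i\le n$ let $s_i=\delta^{\,n+1-i}h$ and $g_i=E_{s_i}G$. Fix $i<n$, and put
\[
s=s_{i+1}/2,\qquad r=\frac{\alpha}{\lambda|\theta|s}.
\]
Since $s_{i+1}\ge\delta^nh$, the hypothesis on $n$ gives $r\le\delta h$. Also $\lambda s_ir|\theta|=2\alpha\delta$.

By \eqref{QU} and \eqref{Ghyp} we have $\|g_i-Qg_i\|\lesssim h$. For $0\le t\le r$, write
\[
U^b_tg_i-g_i=[U^b_t,E_{s_i}]G+E_{s_i}(U^b_tG-G).
\]
By \eqref{UU} and \eqref{Ghyp}, this shows that $\omega_b(g_i,r)\lesssim\delta+h$. Lemma \ref{gap} now gives
\begin{equation}\label{lower}
\|g_i\|\lesssim\omega_a(g_i,s)+\delta+h .
\end{equation}

Next we bound $\omega_a(g_i,s)$ by the loss of norm under further averaging. For $0\le t,t'\le s$, the group law and \eqref{DV} give
\[
\|U^a_tg_i-g_i\|\lesssim\|U^a_{t+t'}g_i-E_{2s}g_i\|+\|U^a_{t'}g_i-E_{2s}g_i\|.
\]
Square this and average in $t'$. Using the variance identity and then \eqref{DV}, we obtain
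\begin{align*}
\omega_a(g_i,s)^2&\lesssim\frac1{2s}\int_0^{2s}\|U^a_tg_i-E_{2s}g_i\|^2\,dt
=\frac1{2s}\int_0^{2s}\|U^a_tg_i\|^2\,dt-\|E_{2s}g_i\|^2\\
&=\|g_i\|^2-\|E_{2s}g_i\|^2+O(h).
\end{align*}
For $0\le t\le s_i$ we have $\|E_{2s}U^a_tG-E_{2s}G\|\lesssim t/s\lesssim\delta$. Hence $\|E_{2s}g_i-g_{i+1}\|\lesssim\delta$. Combining these facts with \eqref{lower}, we find a constant $C_1\ge2$ such that
\[
\|g_i\|^2\le C_1\big(\|g_i\|^2-\|g_{i+1}\|^2\big)+O(\delta+h).
\]
That is,
\[
\|g_{i+1}\|^2\le(1-C_1^{-1})\|g_i\|^2+O(\delta+h).
\]
After $n$ steps, $\|g_n\|^2\lesssim(1-C_1^{-1})^n+2^{-n}+h$.
\end{proof}

\subsection{End of the proof}

Let $R_aF(w):=S_{\psi,h}F(a,w)$, regarded as an operator from $L^2(\R^{1+m})$ to $L^2(\R^m)$, and put $N_a=hR_a^*R_a$. The change of variables $y=w+(x-a)u(a,w)$ shows that $N_aG=J_a^{-1}M_aG$. Here $J_a=1+O(h)$ is the Jacobian of this change of variables, and
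\[
M_aG(x,y):=\psi\Big(\frac{x-a}h\Big)\int h^{-1}\psi\Big(\frac{x+t-a}h\Big)\,U^a_tG(x,y)\,dt .
\]
Only $|t|\le2h$ contributes to the integral. By \eqref{DV}, \eqref{QU}, the group law and $\Lip\psi\le1$, we have for $|t|\le h$
\begin{equation}\label{M}
\|M_a\|\lesssim1,\qquad\|[Q,M_a]\|\lesssim h,\qquad\|U^a_tM_a-M_a\|+\|M_aU^a_t-M_a\|\lesssim|t|/h .
\end{equation}

With $N=h^{-1}\int_IN_a\,da$, we have $\|S_{\psi,h}F\|_{L^2(I\times\R^m)}^2=\langle NF,F\rangle$. The $N_a$ are self-adjoint and $\|F\|=1$. Therefore
\begin{equation}\label{pairs}
\|S_{\psi,h}F\|_{L^2(I\times\R^m)}^4\le\|NF\|^2\lesssim h+h^{-2}\int_I\int_I\|M_aM_bF\|\,da\,db .
\end{equation}

Put $\Lambda=\lambda h^3$. We may assume that $\Lambda$ is large, since otherwise the proposition is trivial. The pairs with $|a-b|\le h\Lambda^{-1/2}$ contribute $O(\Lambda^{-1/2})$ to \eqref{pairs}.

For any other pair, $\lambda h^2|\theta|\ge\Lambda^{1/2}$. By \eqref{M} and $QF=F$, the function $G=M_bF$ satisfies \eqref{Ghyp}. Apply Lemma \ref{iterate} with the largest $n$ such that $2^{n(n+1)}\le\Lambda^{1/2}$. Then $n\sim\sqrt{\log\Lambda}$, and by \eqref{M}
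\[
\|M_aM_bF\|\lesssim\|M_aE_{\delta h}G\|+\delta\lesssim e^{-\gamma\sqrt{\log\Lambda}}+h^{1/2}.
\]
Insert this in \eqref{pairs} and take fourth roots. This proves Proposition \ref{long}, and with it the Main Theorem. \qed

\section{Proof of Theorem \ref{diff}}

It suffices to work on one set $\Omega$ from Lemma \ref{pieces}. Replacing $v$ by $(1,u)$ multiplies the radii at each point by a constant, which does not affect either conclusion. Now $\Gamma=\R^3$, and $u$ is bounded on $\Omega$. As explained after Lemma \ref{extend}, the operator estimates of Section 3 hold for $u$ with the output measured in $L^2(\Omega)$. Assume $\|f\|=1$, take $j$ large, and put
\[
\mathcal M_jg:=\sup_{2^{-j-1}\le r\le2^{-j}}|A_rg|.
\]

Let $\Pi_l$ be the vertical multiplier with symbol $\chi(2^{-l}\eta)$, where $\chi$ is smooth, equals $1$ on $|\eta|\le1$ and is supported in $|\eta|\le2$. Define $n=n(j)$ by $2^n\le j<2^{n+1}$, and split
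\[
f=f_n^-+f_n+f_n^+,\qquad f_n^-=\Pi_{2^{n-1}}f,\qquad f_n^+=f-\Pi_{2^{n+3}}f .
\]

\medskip
\noindent{\bf Low frequencies.} By Lemma \ref{compare},
\[
\Big\|\sup_{2^{-j-1}\le r\le2^{-j}}\Big|A_rf_n^--\frac1{2r}\int_{-r}^rf_n^-(x+t,y)\,dt\Big|\Big\|_{L^2(\Omega)}\lesssim2^{-j}\|\nabla_yf_n^-\|\lesssim2^{-j/2}.
\]
These errors are summable, so they tend to zero almost everywhere. The horizontal averages of $f_n^-$ are dominated by the composition of the Hardy--Littlewood maximal operators in $x$ and in $y$, applied to $f$. By density they tend to $f$ almost everywhere as $j\to\infty$.

\medskip
\noindent{\bf High frequencies.} The function $f_n^+$ has frequencies $|\eta|\ge2^{4j}$. By \eqref{band} and Proposition \ref{long}, every profile $\psi$ satisfies
\[
\|S_{\psi,2^{-j}}f_n^+\|_{L^2(\Omega)}\lesssim e^{-\gamma\sqrt j}.
\]
For each integer $L$, choose $L$ functions supported in $[-1,1]$, with Lipschitz constants $O(L)$, such that every kernel $(2\rho)^{-1}\mathbf 1_{[-\rho,\rho]}$ with $1/2\le\rho\le1$ is within $O(L^{-1/2})$ of one of them in $L^2(\R)$. Estimating the error by the Cauchy--Schwarz inequality in $t$, we get
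\[
\|\mathcal M_jf_n^+\|_{L^2(\Omega)}\lesssim L^2e^{-\gamma\sqrt j}+L^{-1/2}.
\]
With $L=j^4$ this is summable in $j$. Thus $\mathcal M_jf_n^+\to0$ almost everywhere.

\medskip
\noindent{\bf Middle frequencies.} We have shown that $D_j\le\mathcal M_jf_{n(j)}+o(1)$ almost everywhere on $\Omega$. Each frequency $\eta$ occurs in $O(1)$ of the functions $f_n$, and for those $n\lesssim\log\log(10+|\eta|)$. Since $\mathcal M_j$ is bounded on $L^2$ uniformly in $j$,
\[
\sum_jj^{-1}\|\mathcal M_jf_{n(j)}\|_{L^2(\Omega)}^2\lesssim\sum_n\|f_n\|^2\lesssim1 .
\]
So $\sum_jj^{-1}(\mathcal M_jf_{n(j)})^2$ is finite almost everywhere. Kronecker's lemma gives (i).

For (ii) we use the Rademacher--Menshov argument. Fix a profile $\varphi\ge0$ that is positive on $[-1/2,1/2]$, and write $S_j=S_{\varphi,2^{-j}}$. Then $\mathcal M_jg\lesssim S_{j-1}|g|$. Each difference $S_{j+1}-S_j$ comes from a bounded multiple of a profile of integral zero. Given disjoint blocks $[j',j'')$ of integers, apply Theorem \ref{kernels} with a random sign on each block. This gives
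\[
\sum_{\text{blocks}}\|(S_{j''}-S_{j'})g\|_{L^2(\Omega)}^2\lesssim\|g\|^2 .
\]
An initial segment of $2^n$ consecutive integers is a union of dyadic blocks, with at most one of each length. Summing over the $n+1$ lengths yields
\[
\Big\|\max_{2^n\le j<2^{n+1}}\mathcal M_jg\Big\|_{L^2(\Omega)}\lesssim n\|g\|.
\]
Under the hypothesis of (ii) we have $\sum_nn^2\|f_n\|^2<\infty$. Hence $\mathcal M_jf_{n(j)}\to0$ almost everywhere, which proves (ii). \qed

\end{document}
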